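\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Emp}[Thm]{}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\bO}{\mathbb{O}}
\newcommand{\C}[1]{\mathcal{#1}}
\newcommand{\Fl}{\mathcal{F}\ell}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fk}{\mathsf{k}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\gm}{\gamma}
\newcommand{\dt}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ep}{\epsilon}
\newcommand{\ba}{\boldsymbol{\alpha}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ov}{\overline}
\newcommand{\bs}{\backslash}
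\newcommand{\fin}{{\operatorname{fin}}}
\newcommand{\st}{{\operatorname{st}}}
\newcommand{\Lo}{\otimes^{L}}
\DeclareMathOperator{\Spr}{Spr}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cyc}{Cyc}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Spin}{Spin}

\begin{document}

\title[Affine Springer fibers and characteristic two]
{Affine Springer fibers of classical groups and Green functions in characteristic two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
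For symplectic and spin groups in characteristic zero, we compute the top homology, modulo the centralizer, of the generic affine Springer fiber attached to any conjugacy class of the Weyl group. As a representation of the Weyl group, it is the total cohomology of a Springer fiber in characteristic two. This gives the number of centralizer orbits on irreducible components, and the number of left $S$-cells in every finite $S$-cell.
\end{abstract}
\maketitle

\tableofcontents

\section*{Introduction}

\begin{Emp}\label{E:intro}
{\bf Affine $S$-cells and affine Springer fibers.}
(a) Let $G$ be a simply connected semisimple group over an algebraically closed field $\fk$ of characteristic zero. Let $\mathfrak g$ be its Lie algebra, $W_\fin$ its Weyl group and $W=W_\fin\ltimes X_*$ its affine Weyl group.

Fix a conjugacy class $w$ of $W_\fin$. Among the topologically nilpotent regular semisimple elements of $\mathfrak g(\!(t)\!)$ with centralizer of type $w$, consider those whose root valuations are as small as possible. Their characteristic polynomials form the minimal Goresky--Kottwitz--MacPherson (GKM) stratum $\fc_w$. A {\em generic element of type $w$} is an element $\gm$, with coefficients in an algebraically closed extension of $\fk$, lying over the generic point of $\fc_w$. (For $\fk=\ov\Q$, very general complex elements of the stratum are generic.) We write $\Fl_\gm$ for the affine Springer fiber of $\gm$ in the affine flag variety, and $\dt_w$ for its dimension.

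(b) Lusztig~\cite{Lu3} partitioned $W$ into $S$-cells $W_w$. Finkelberg, Kazhdan and Varshavsky~\cite{FKV} proved that $W_w$ is the set of generic relative positions of pairs of irreducible components of $\Fl_\gm$, and that it is finite exactly when $w$ is elliptic. To go further, one needs to know how many components there are and which representation they span.

(c) The components form a basis of $M_w:=H_{2\dt_w}(\Fl_\gm,\Q)$. This space carries commuting actions of $W$ and of a group $\Pi$, generated by the centralizer of $\gm$ and by the monodromy along $\fc_w$ (see~\ref{E:Mw}). Let $M_w^\st$ be the space of coinvariants of the centralizer. Its dimension is the number of centralizer orbits on components.

We will see that $W_w$ is in bijection with the set of $\Pi$-orbits on pairs of components. A {\em left $S$-cell} is the part of $W_w$ where the second component lies in a given $\Pi$-orbit.
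\end{Emp}

\begin{Emp}
{\bf Earlier work.}
(a) For $w=1$, the space $M_w^\st$ is the regular representation of $W_\fin$, by Tsai~\cite{Ts} and Yun~\cite{Y3}. In type $A$ it is the total cohomology of a Springer fiber, by Kivinen--Tsai~\cite{KT} and Yun~\cite{Y3}. In other types, the fibers have been studied for homogeneous $\gm$ by Oblomkov--Yun~\cite{OY}, for certain Coxeter classes of Levi subgroups by Boixeda Alvarez--Hoang~\cite{BH}, and in dimension two by Lusztig~\cite{Lu7}.

(b) Suppose that $\gm$ is a generic lift of a nilpotent element $e\in\mathfrak g$. Let $\Spr_e$ be the Springer fiber of $e$, and $\Gamma_e$ the component group of its centralizer. As reported in~\cite{Y3}, Lusztig found in many examples that $M_w^\st\simeq H^*(\Spr_e)^{\Gamma_e}$. Yun~\cite{Y3} proved a lower bound: $M_w^\st$ contains the image in $H^*(\Spr_e)$ of the cohomology of the flag variety.

We determine $M_w^\st$ for all $w$ in types $B$, $C$ and $D$. The answer is indeed the cohomology of a Springer fiber, but that Springer fiber lives in characteristic two.
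\end{Emp}

\begin{Emp}\label{E:uw}
{\bf Unipotent classes in characteristic two.}
(a) Let $G$ be $\Spin_{2n+1}$, $\Sp_{2n}$ or $\Spin_{2n}$. Let $G^\flat$ be, respectively, $\Sp_{2n}$, $\Sp_{2n}$ or $\SO_{2n}$ over $\ov{\mathbb F}_2$. We identify the Weyl groups of $G$ and $G^\flat$ as groups of signed permutations.

(b) An elliptic class $w$ consists of negative cycles of lengths $\mu_1\geq\dots\geq\mu_k>0$, with $k$ even in type $D$. Let $u_w\in G^\flat$ be an orthogonal sum of $k$ single unipotent Jordan blocks, of sizes $2\mu_1,\dots,2\mu_k$.

(c) An arbitrary class $w$ is elliptic in the Weyl group of a Levi subgroup of $G^\flat$. Let $u_w$ be the unipotent element of this Levi subgroup which is regular in the general linear factors and is given by (b) in the remaining factor. The assignment $w\mapsto u_w$ is Lusztig's map $\Phi$ of~\cite{Lu5} in characteristic two.

(d) For a unipotent $u\in G^\flat$, let $\Spr_u$ be the variety of Borel subgroups containing $u$, and $\Gamma_u$ the component group of its centralizer. Representations of $W_\fin$ are defined over $\Q$, so we may view the $\ell$-adic cohomology $H^*(\Spr_u)$ as a rational representation. Springer actions are normalized to be trivial on $H^0$.
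\end{Emp}

\begin{Thm}\label{T:main}
Let $G$ be a symplectic or spin group, $w$ a conjugacy class of $W_\fin$, and $u=u_w$.

(a) There is an isomorphism of representations of $W_\fin$
\[
M_w^\st\simeq H^*(\Spr_u).
\]
In particular, the number of centralizer orbits on irreducible components of $\Fl_\gm$ is the Euler characteristic of $\Spr_u$.

(b) If $w$ is elliptic, the isomorphism can be chosen to match the $\Pi$-isotypic summands with the $\Gamma_u$-isotypic summands, and invariants with invariants. In particular, the finite $S$-cell $W_w$ consists of exactly $\dim H^*(\Spr_u)^{\Gamma_u}$ left $S$-cells.
\end{Thm}

\begin{Emp}
{\bf Remarks.}
(a) The right-hand sides are computed by the Lusztig--Shoji algorithm~\cite[\S24]{Lu2}. For example, take $G=\Sp_{12}$ and $\mu=(4,2)$. Then $\gm$ is a generic lift of the distinguished nilpotent $e$ of Jordan type $(8,4)$, and
\[
M_w^\st\simeq E_{(6),\emptyset}\oplus E_{(5),(1)}\oplus E_{(4),(2)}\oplus E_{\emptyset,(6)}
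\]
has dimension $23$. In characteristic zero, $H^*(\Spr_e)^{\Gamma_e}$ and $H^*(\Spr_e)$ have dimensions $22$ and $29$.

(b) The representation $H^*(\Spr_u)$ determines the class of $u$. So $M_w^\st\simeq M_{w'}^\st$ over $W_\fin$ if and only if $u_w$ and $u_{w'}$ are conjugate, that is, $w$ and $w'$ define the same stratum in the sense of~\cite{Lu6}.

(c) We do not treat exceptional groups, non-generic elements, or non-trivial characters of the centralizer.
\end{Emp}

\begin{Emp}
{\bf The method.}
(a) We compare two chains of two-sided ideals in the completion of $\Q[W]$ at the trivial central character. The first comes from the affine Steinberg variety, as in the finite case~\cite{KL1}. Using~\cite{FKV}, we show that its layers are the squares $(M_w\otimes M_w)_\Pi$. The second comes from the unipotent variety of $G^\flat$. Following Kato~\cite{Ka}, we view the summands of $H^*(\Spr_u)$ as its standard modules.

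(b) Characteristic two enters through symbols. A symbol in characteristic two is a sum of two symbols in characteristic zero, and these belong to the two factors of the reductive quotient of a parahoric subgroup. For trivial local systems, this is the mechanism behind Lusztig's $2$-special representations~\cite{Lu6}; their relation to parahoric reductions is studied by Chua~\cite{Ch1,Ch2}, after Yun~\cite{Y2}. In this way we get an inclusion of one chain in the other.

(c) The main new ingredient is a parity principle (Lemma~\ref{L:parity}). Take a bimodule built from squares, and form its derived tensor product with the same module on both sides. Then the lowest homology lies in even degree, so different layers cannot cancel there. This forces the two chains to agree, and forces $M_w^\st$ to be a sum of standard modules for elliptic $w$.
\end{Emp}

\begin{Emp}
{\bf Plan.}
Sections 1 and 2 construct the first chain and are valid for every $G$. Section 3 constructs the second chain, and Section 4 deals with symbols. In Section 5 we derive Theorem~\ref{T:main} from the equality of the chains, which is proved in Section 6.
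\end{Emp}

\section{Top homology of affine Springer fibers}

\begin{Emp}\label{E:FKV}
{\bf Notation and recollections.}
Let $I\subset\C LG$ be an Iwahori subgroup and $\C I^+$ the Lie algebra of its prounipotent radical. For $x\in W$, set $\C I(x)^+:=\C I^+\cap\Ad_x\C I^+$, and write $\pi(x)=w$ if $x\in W_w$. Let $\C N_w\subset\mathfrak g(\!(t)\!)$ and $\C I_w^+\subset\C I^+$ be the preimages of $\fc_w$. Let $\St$ be the space of triples $(\gm',g_1I,g_2I)$ with $\gm'\in\Ad_{g_1}\C I^+\cap\Ad_{g_2}\C I^+$. Codimensions are computed modulo a high power of $t$. We use the following results.

(a) A GKM stratum over which affine Springer fibers have dimension $\dt$ is irreducible, of codimension at least $\dt$ in the space of topologically nilpotent characteristic polynomials. Both $\fc_w$ and $\C I_w^+\subset\C I^+$ have pure codimension $\dt_w$. See~\cite[Corollaries 3.4.5, 3.4.9]{BKV} and~\cite[3.3--3.7]{FKV}.

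(b) The generic point of $\C I(x)^+$ lies over the generic point of $\fc_{\pi(x)}$. For $\gm$ generic of type $w$, an element $x$ is the generic relative position of two components of $\Fl_\gm$ if and only if $\pi(x)=w$. See~\cite[Theorems 3.8, 4.9]{FKV}.

(c) The reduced stack $[\C LG\bs\C N_w]_{\rm red}$ has a smooth atlas $\ft_{w,\mathbf r}$, which is finite \'etale over $\fc_w$. Here smoothness is understood in the pro-smooth sense. See~\cite[Corollary 4.1.12]{BKV} and~\cite[4.7, 5.4]{FKV}. Consequently, base change along the geometric point of this stack given by a generic $\gm$ is flat and preserves reducedness.
\end{Emp}

\begin{Emp}\label{E:cycles}
{\bf The Springer action on cycles.}
Let $K$ be a set of simple reflections generating a finite subgroup $W_K\subset W$. Let $P_K$ be the corresponding parahoric subgroup, $G_K$ its reductive quotient, $\C U_K$ the nilpotent cone of $G_K$, and $\Fl^K=\C LG/P_K$. For $E\in\Irr W_K$, let $d_K(E)$ be the dimension of the Springer fiber attached to $E$ by the Springer correspondence of $G_K$.

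Let $X$ be a scheme of finite type over $[\C U_K/G_K]$, and let $p\colon\wt X\to X$ be the pullback of the Springer resolution. Assume that $\dim\wt X\leq m$.

(a) The group $W_K$ acts on the Borel--Moore homology of $\wt X$. The action is compatible with closed embeddings, with smooth pullbacks and with shrinking $K$. In degree $2m$, this homology is spanned freely by the $m$-dimensional components. By (b) below, the action preserves the space $\Cyc_m(\wt X)$ of rational cycles.

(b) Let $K=\{s\}$. Then $1+s=\nu^!\nu_*$, where $\nu$ is the Grothendieck alteration of $\Lie G_K$. Indeed, as an identity of endomorphisms of the Grothendieck sheaf, this can be checked on the regular semisimple locus. The source of $\nu$ is the divisor of a section $\varphi$ of a line bundle on $\Lie G_K\times\mathbb P^1$.

Let $C$ be an $m$-dimensional component of $\wt X$. If $\dim p(C)<m$, we get $s[C]=-[C]$. Otherwise $C\to p(C)$ is birational, and $(1+s)[C]$ is the divisor of $\varphi$ on the $\mathbb P^1$-bundle of flags over $p(C)$. This divisor is effective, with support $p^{-1}(p(C))$. This is a form of Hotta's local formula~\cite{Ho}.

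(c) Let $E\in\Irr W_K$ correspond to an orbit $\bO$ and a local system $\rho$. Filtering $X$ by the preimages $X_\bO$ of orbits, we get
\[
\Hom_{W_K}(E,\Cyc_m(\wt X))=\bigoplus_\eta H^0(\eta,\rho),
\]
where $\eta$ runs over the generic points of the components of $X_\bO$ of dimension $m-d_K(E)$.
\end{Emp}

\begin{Emp}\label{E:Mw}
{\bf The module $M_w$.}
(a) Let $\Omega$ be the function field of $\fc_w$. We take for $\gm$ the value of the Kostant section at the generic point, and consider $\Fl_\gm$ over $\ov\Omega$. It is equidimensional~\cite{KL2}. Applying~\ref{E:cycles} to bounded parts of its images $\Fl_\gm^K\subset\Fl^K$, we get Lusztig's action~\cite{Lu3} of $W$ on $M_w$.

(b) The centralizer $T$ of $\gm$ in $\C LG$ acts on the set of components through $\pi_0(T)=(X_*)_w$. This group has rank $\dim\ft^w$, where $\ft$ is the Cartan subalgebra. A lattice of finite index in it acts freely, with finitely many orbits~\cite{KL2}.

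Let $\La\subset\Pi$ be the images of $T$ and of $T\rtimes\Gal(\ov\Omega/\Omega)$ in the permutation group of the components. The lattice and representatives of its orbits are defined over a finite extension of $\Omega$. Hence $\Pi/\La$ is finite, and $\Pi$ acts with finite stabilizers. In particular, $M_w$ is a finitely generated projective module over both $\Q[\Pi]$ and $\Q[\La]$. The group $\Pi$ commutes with $W$, and $M_w^\st=(M_w)_\La$.
\end{Emp}

\begin{Emp}\label{E:center}
{\bf The action of the center.}
(a) Set $A:=\Q[W]$ and $Z:=\Q[X_*]^{W_\fin}$. Let $\fm\subset Z$ be the augmentation ideal, and denote $\fm$-adic completion by a hat. Taking logarithms identifies $\wh A$ with the completion of $\Q[W_\fin]\ltimes\Sym\mathfrak h$, where $\mathfrak h=X_*\otimes\Q$. The simple $\wh A$-modules are the $E\in\Irr W_\fin$, with trivial action of $X_*$.

(b) By a theorem of Yun~\cite[Theorem 1.3]{Y1}, $M_w$ has a finite filtration, stable under $W$ and $T$, on whose quotients $Z$ acts through the natural map $Z\to\Q[(X_*)_w]$. This map is finite, and the augmentation ideal is the only prime above $\fm$. So $M_w$ is finitely generated over $Z$, and $\wh M_w$ is also its completion at the augmentation ideal of $\Q[\La]$.

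(c) In particular, $M_w^\st$ is an $\wh A$-module of finite length. Its restriction to $W_K$ is therefore isomorphic to the pullback, along $W_K\to W_\fin$, of its restriction to $W_\fin$.

(d) Let $e\in\Q[W_\fin]$ be an idempotent. Then $eM_w$ is projective over $\Q[\La]$. So $e\wh M_w$ vanishes if $eM_w^\st=0$, and has Krull dimension $\dim\ft^w$ over $\wh Z$ otherwise.
\end{Emp}

\begin{Emp}
{\bf Notation.}
Let $d(w)$ be the largest dimension of a fiber of one of the projections $\Fl_\gm\to\Fl^K$. These fibers are Springer fibers of the groups $G_K$, and $d(w)\leq\dt_w$.
\end{Emp}

\begin{Lem}\label{L:red}
(a) If $E\in\Irr W_K$ occurs in $M_w$, then $d_K(E)\leq d(w)$.

(b) For some maximal $K$, there is an $E\in\Irr W_K$ occurring in $M_w^\st$ with $d_K(E)=d(w)$.

(c) Assume that $\C I(y)^+$ lies in the closure of $\Ad(I)\C I(x)^+$. Then $d(\pi(y))\geq d(\pi(x))$, and either $\pi(y)=\pi(x)$ or $\dt_{\pi(y)}>\dt_{\pi(x)}$.
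\end{Lem}

\begin{proof}
(a) follows from~\ref{E:cycles}(c).

(b) The value $d=d(w)$ is attained for a maximal $K$, at a point where the reduction of $\gm$ lies in some orbit $\bO\subset\C U_K$. The preimage of $\bO$ in $\C I^+$ has pure codimension $d$. Let $Y$ be the closure of a component of this preimage containing a conjugate $\gm'$ of $\gm$.

The generic point of $Y$ has an affine Springer fiber of dimension at least $d$. By~\ref{E:FKV}(a), $Y$ maps into the closure of a stratum $\fc'$ of codimension at least $d$. This closure contains $\fc_w$. Let $Y'$ be a component of $Y\cap\C I_w^+$ through $\gm'$. It dominates $\fc_w$. By Krull's theorem, its codimension in $Y$ is at most that of $\fc_w$ in $\ov{\fc'}$, hence at most $\dt_w-d$. Thus $Y'$ has codimension at most $\dt_w$ in $\C I^+$, and so it is a component of $\C I_w^+$.

The image of $\Fl_\gm\to[I\bs\C I_w^+]$ contains all points over the generic point of $\fc_w$. Hence some generic point of $\Fl_\gm$ maps to the generic point of $Y'$. The reduction there lies in $\ov\bO$, and thus in $\bO$, by maximality of $d$. Let $E$ correspond to $(\bO,1)$. By~\ref{E:cycles}(c), its multiplicity space in $M_w$ is a non-zero permutation representation of $T$. So it has non-zero coinvariants.

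(c) Fix a Schubert variety in $\Fl^K$ and an integer $d$. Consider those $\gm'\in\C I^+$ for which $\Fl_{\gm'}\to\Fl^K$ has a fiber of dimension at least $d$ over this variety. They form an $I$-stable set, which is closed by properness. With~\ref{E:FKV}(b), this gives the first assertion. Next, $\fc_{\pi(y)}$ lies in the closure of $\fc_{\pi(x)}$, and the second assertion follows from~\ref{E:FKV}(a).
\end{proof}

\begin{Lem}\label{L:Levi}
Let $L\subset G$ be a Levi subgroup with Weyl group $W_L$, and let $w$ be a class of $W_L$. Let $M_{L,w}^\st$ be the analog of $M_w^\st$ for the derived group of $L$. Then $M_w^\st\simeq\Ind_{W_L}^{W_\fin}M_{L,w}^\st$ as representations of $W_\fin$.
\end{Lem}

\begin{proof}
We may assume that $\gm\in\mathfrak l(\!(t)\!)$. Choose a parabolic subgroup $P=LN$. Let $\Gr_\gm$ and $\Gr_\gm^L$ be the affine Springer fibers in the affine Grassmannians of $G$ and $L$. Let $\Gr'$ be the disjoint union of the intersections of $\Gr_\gm$ with the connected components of the affine Grassmannian of $P$. Formula~\ref{E:cycles}(c) involves only generic points. So we can compute the $W_\fin\times T$-module $M_w$ using $\Gr'$ instead of $\Gr_\gm$.

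Take a point $l\in\Gr_\gm^L$, and set $\gm_l=\Ad_l^{-1}\gm$. Conjugating $\gm_l$ identifies $\C LN$ with $\gm_l+\C L\fn$. Hence the fiber of $\Gr'$ over $l$ is $(\gm_l+\C L^+\fn)/\C L^+N$. Filtering $N$ by its central series, as in~\cite[\S5]{KL2}, we see that the reduction map
\[
\Gr'\to\Gr_\gm^L\times_{[\mathfrak l/L]}[\mathfrak p/P]
\]
is an iterated affine space bundle. Its relative dimension is the valuation of $\det(\operatorname{ad}\gm|\fn)$, which equals $\dt_w-\dim\Gr_\gm^L$ by~\cite{Be}. Pullback along this map is therefore bijective on top cycles.

Now restrict the Grothendieck sheaf of $G$ to $[\mathfrak p/P]$, and take its direct image with compact supports to $[\mathfrak l/L]$. Each $P$-orbit on the flag variety contributes one copy of the Grothendieck sheaf of $L$. So the result is the intermediate extension of its restriction to the regular semisimple locus. There, and hence everywhere, it is $\Ind_{W_L}^{W_\fin}$ of the Grothendieck sheaf of $L$. By base change, $M_w$ is induced from the top homology of $\Fl_\gm^L$, compatibly with $T$.

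Finally, let $Q_L$ be the coroot lattice of $L$. The group $(X_*)_w$ acts transitively on the set $X_*/Q_L$ of connected components of $\Fl^L$, and the stabilizer is the image of $(Q_L)_w$. So the $T$-coinvariants of the top homology of $\Fl^L_\gm$ are $M_{L,w}^\st$.
\end{proof}

\section{The filtration by $S$-cells}

\begin{Emp}\label{E:bimod}
{\bf Construction.}
(a) Let $\C H$ be the $\Q$-vector space with basis $\{h_x\}_{x\in W}$. Take $K,K'$ as in~\ref{E:cycles}, and a finite subset $\Theta=W_K\Theta W_{K'}$ of $W$ which is downward closed in the Bruhat order. Consider the triples $(\gm',g_1I,g_2I)\in\St$ with $g_1\in P_K$ and $g_2\in I\Theta I$, where $\gm'$ is taken modulo $t^N\Lie P_K$ for a large $N$.

They form a scheme of finite type, which is a pullback of the Springer resolution of $G_K\times G_{K'}$. The triples in relative position $x\in\Theta$ form an irreducible subvariety. Its dimension does not depend on $x$, because $\C I(x)^+$ has codimension $\ell(x)$ in $\C I^+$. Identifying $h_x$ with its closure, we get an action of $W_K\times W_{K'}$ on the span of $\{h_x\}_{x\in\Theta}$.

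(b) Before truncation, all these schemes are charts of closed substacks of $[\C LG\bs\St]$. By~\ref{E:cycles}(a),(b), the action of a simple reflection does not depend on the choices. So $W\times W$ acts on $\C H$, and $h_x\mapsto h_{x^{-1}}$ interchanges the two factors.

(c) Let $\sharp$ be the anti-involution of $A$ given by $x\mapsto x^{-1}$. It turns a left module $Y$ into a right module $Y^\sharp$. Using it, we regard representations of $W\times W$ as $A$-bimodules.
\end{Emp}

\begin{Prop}\label{P:layers}
(a) The map $a\mapsto h_1a$ is an isomorphism of bimodules $A\simeq\C H$. Under it, $h_x^\sharp=h_{x^{-1}}$.

(b) Let $s$ be a simple reflection. If $h_y$ occurs in $sh_x$ or in $h_xs$, then $d(\pi(y))\geq d(\pi(x))$, and either $\pi(y)=\pi(x)$ or $\dt_{\pi(y)}>\dt_{\pi(x)}$. Thus the $h_x$ with $x\in W_w$ form a basis of a subquotient bimodule $\C H_w$ of $A$.

(c) Relative position is a bijection from the set of $\Pi$-orbits on pairs of components of $\Fl_\gm$ onto $W_w$. There is an isomorphism of bimodules
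\[
\C H_w\simeq(M_w\otimes M_w)_\Pi,
\]
and $\C H_w$ has the same left annihilator as $M_w$.
\end{Prop}

\begin{proof}
Apply~\ref{E:cycles}(b) with $K=\emptyset$ and $K'=\{s\}$. If $xs<x$, then $h_xs=-h_x$. If $xs>x$, then $h_x(1+s)$ is an effective cycle involving only $y\leq xs$. It does involve $xs$, because $\C I(xs)^+\subset\C I(x)^+$. So $a\mapsto h_1a$ is triangular with non-zero diagonal.

For $x=1$, the section $\varphi$ is locally $cv^2$. Here $c$ is the coordinate of $\gm'$ at the simple root of $s$, and $v$ is a coordinate on $\mathbb P^1$. Hence $h_1s=h_1+h_s$, and by symmetry this equals $sh_1$. This proves (a).

If $h_y$ occurs in $h_xs$, the description of the support in~\ref{E:cycles}(b) shows that $\C I(y)^+$ lies in the closure of $\Ad(I)\C I(x)^+$. Since $\pi(x^{-1})=\pi(x)$, assertion (b) follows from Lemma~\ref{L:red}(c).

For (c), let $\St_w\subset\St$ be the preimage of $\fc_w$. By~\ref{E:FKV}(c), the map
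\[
q\colon\Fl_\gm\times\Fl_\gm\to[\C LG\bs\St_w]_{\rm red}
\]
is flat. Take two components of the source with the same generic relative position $x$. Their generic points both map to the generic point of the irreducible substack of triples in position $x$. So they become $\C LG$-conjugate after we embed their residue fields in a common algebraically closed field. The two embeddings agree on $\Omega$, since the characteristic polynomial is invariant. Hence they differ on $\ov\Omega$ by an element of the Galois group, and the conjugating element centralizes $\gm$. So the two components lie in one $\Pi$-orbit. Together with~\ref{E:FKV}(b), this gives the bijection.

Thus, for $x\in W_w$, the locally finite cycle $q^*h_x$ is the sum of the components in one $\Pi$-orbit. The divisors of~\ref{E:cycles}(b), restricted over $\fc_w$, commute with the base change of~\ref{E:FKV}(c). Therefore $q^*$ is a $W\times W$-equivariant isomorphism from $\C H_w$ onto the span of the orbit sums. Stabilizers are finite, so $m\mapsto\sum_{g\in\Pi}gm$ identifies $(M_w\otimes M_w)_\Pi$ with the same span.

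Finally, this span contains the cycle $\sum_CC\times C$, where $C$ runs over all components. Its left annihilator is the annihilator of $M_w$.
\end{proof}

\begin{Emp}\label{E:Jd}
{\bf Notation.}
(a) Let $J_d\subset A$ be the span of the $h_x$ with $d(\pi(x))\geq d$. By Proposition~\ref{P:layers}, it is a two-sided ideal stable under $\sharp$, and it annihilates $M_w$ if $d(w)<d$. Ordering the classes by $\dt_w$, we get finite filtrations of $J_d$, $J_d/J_{d+1}$ and $A/J_d$. Their quotients are the $\C H_w$ with $d(w)\geq d$, $d(w)=d$ and $d(w)<d$, respectively.

(b) For a bimodule $N$ and a left $\wh A$-module $Y$ of finite length, set
\[
\langle N\rangle_Y:=Y^\sharp\Lo_AN\Lo_AY.
\]
If $N$ is a subquotient of $A$, this complex does not change when $A$ and $N$ are replaced by their completions.
\end{Emp}

\begin{Lem}\label{L:parity}
Let $N$ be a bimodule with a finite filtration whose quotients are the $\C H_w$, $w\in\Sigma$. Assume that $Y^\sharp\Lo_AM_w\neq0$ for some $w\in\Sigma$. Then $\langle N\rangle_Y\neq0$, and its lowest non-zero homology lies in even degree.
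\end{Lem}

\begin{proof}
Let first $N=\C H_w$. Resolve $Y^\sharp$ by finitely generated projective modules, and tensor with $M_w$. We get a complex $C$ of finitely generated projective $\Q[\Pi]$-modules, and $\langle\C H_w\rangle_Y=(C\otimes C)_\Pi$. This is zero if $C$ is acyclic. Otherwise let $H=H_i(C)$ be the lowest non-zero homology. Then $(C\otimes C)_\Pi$ has no homology below degree $2i$, and its homology in degree $2i$ is $(H\otimes H)_\Pi$.

The module $H$ is killed by a power of $\fm$. By~\ref{E:center}(b), it is finite-dimensional and $\La$ acts on it unipotently. So $H_\La$ is a non-zero rational representation of the finite group $\Pi/\La$. It carries an invariant scalar product, whence $(H\otimes H)_\Pi\neq0$.

It remains to pass to extensions. Let $C'\to C\to C''$ be a distinguished triangle, where $C'$ and $C''$ have their lowest homology in even degrees $i'$ and $i''$. If $i''\leq i'$, then $H_{i''}(C)$ maps onto $H_{i''}(C'')$. If $i'<i''$, then $H_{i'+1}(C'')=0$, so $H_{i'}(C')$ injects into $H_{i'}(C)$. In both cases the lowest homology of $C$ lies in degree $\min(i',i'')$.
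\end{proof}

\section{Standard modules in characteristic two}

From now on, $G$ and $G^\flat$ are as in~\ref{E:uw}. Results of the following kind are due to Kato~\cite{Ka} in good characteristic. We give a proof which applies in characteristic two.

\begin{Emp}\label{E:green}
{\bf Notation.}
(a) For a unipotent $u\in G^\flat$, let $Z_u$ be its centralizer and $r(u)$ the rank of $Z_u$. The group $\Gamma_u$ is an elementary abelian $2$-group~\cite{LS}. The Springer correspondence of $G^\flat$ attaches a pair $(u_E,\rho_E)$ to each $E\in\Irr W_\fin$. We set $d(E):=\dim\Spr_{u_E}$.

(b) The odd cohomology of $\Spr_u$ vanishes, and every character of $\Gamma_u$ occurring in $H^*(\Spr_u)$ occurs in the top degree. This is contained in~\cite[Theorems 24.4, 24.8]{Lu2}, which hold for classical groups in every characteristic.

(c) For each $E$, choose a primitive idempotent $e_E=e_E^\sharp\in\Q[W_\fin]$ of type $E$. Let $J'_d\subset\wh A$ be the two-sided ideal generated by the $e_E$ with $d(E)\geq d$. When $d$ is fixed, we write
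\[
\ov A:=\wh A/J'_{d+1},\qquad e:=\sum_{d(E)=d}e_E,\qquad B:=e\ov Ae.
\]
Then $B/\rad B=\prod_{d(E)=d}\Q e_E$. For $d(E)=d$, we set $\Delta(E):=\ov Ae\otimes_B\Q e_E$.
\end{Emp}

\begin{Prop}\label{P:green}
(a) For every left $\wh A/J'_d$-module $Y$, we have $Y^\sharp\Lo_{\wh A}J'_d=0$. In particular, derived tensor products of $\ov A$-modules are the same over $\wh A$ and over $\ov A$.

(b) The right $B$-module $\ov Ae$ is finitely generated and projective. As a representation of $W_\fin$, the module $\Delta(E)$ is the $\rho_E$-isotypic part of $H^*(\Spr_{u_E})$.

(c) Let $\mathfrak b\subset B$ be a non-zero two-sided ideal. Then for some $E$ with $d(E)=d$, the $\wh Z$-module $e_E(B/\mathfrak b)e_E$ is zero or has dimension less than $r(u_E)$.
\end{Prop}

\begin{proof}
We may extend scalars to $\Ql$. We work with graded algebras, and complete at the end.

Let $\C S$ be the Springer sheaf on the unipotent variety of $G^\flat$, and let $R:=\Ext^*(\C S,\C S)$ be its equivariant extension algebra. The Springer action and the Chern classes define a homomorphism $\Ql[W_\fin]\ltimes\Sym\mathfrak h\to R$. (The relations are checked for the Grothendieck sheaf, on the regular semisimple locus.) It is an isomorphism. Indeed, $R$ is the equivariant Borel--Moore homology of the Steinberg variety. So it is free over $\Sym\mathfrak h$ on the classes of the components, and these form a basis of $\End(\C S)=\Ql[W_\fin]$.

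Let $U_d$ be the open set where $\dim\Spr_u<d$, and $R_d$ the extension algebra of $\C S|_{U_d}$. Let $i$ be the closed embedding of $U_{d+1}\smallsetminus U_d$ in $U_{d+1}$. For $d(E)=d$, let $\C F_E$ be the local system $\rho_E$ on the class of $u_E$. Then $e_E\C S|_{U_{d+1}}$ is an even shift of $i_*\C F_E$.

The cohomology of the classifying space of $Z_u^\circ$ is even. By~\ref{E:green}(b) and duality, $i^*\C S$ and $i^!\C S$ are therefore direct sums of even shifts of the $\C F_E$. By induction on $d$, all the $R_d$ are even, and we get exact sequences
\[
0\to\Ext^*(i_*i^*\C S,\C S|_{U_{d+1}})\to R_{d+1}\to R_d\to0.
\]
The kernel contains $e$, and as a left module it is a direct sum of modules $R_{d+1}e_E$ with $d(E)=d$. So it is the ideal generated by $e$. It follows that $\wh A/J'_d$ is the completion of $R_d$, and that $J'_d/J'_{d+1}$ is a direct summand of a sum of copies of $\ov Ae$.

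(a) We use descending induction on $d$. The assertion for $d+1$ gives $Y^\sharp\Lo\ov A=Y^\sharp$, hence $Y^\sharp\Lo\ov Ae=Y^\sharp e=0$. So $Y^\sharp\Lo(J'_d/J'_{d+1})=0$, and the assertion for $d$ follows.

(b) Put $\C F=\bigoplus_E\C F_E$. Up to shift, we have $eR_{d+1}e=\Ext^*(\C F,\C F)$ and $R_{d+1}e=\Ext^*(\C F,i^!\C S)$. The decomposition of $i^!\C S$ shows that the latter is projective over the former. Choosing this decomposition $W_\fin$-equivariantly, we see that $\Delta(E)$ is the multiplicity space of $\C F_E$ in $i^!\C S$. This space is dual, hence isomorphic, to the $\rho_E$-part of $H^*(\Spr_{u_E})$.

(c) The space $e_EBe_{E'}$ is zero unless $u_E$ and $u_{E'}$ lie in the same class $u$. In that case, it is the $\rho_E\rho_{E'}$-isotypic part of the power series ring obtained by completing $H^*_{Z_u^\circ}(\mathrm{pt})$, and products are products of power series.

Choose $0\neq f\in e_E\mathfrak be_{E'}$. The same power series is an element of $e_{E'}Be_E$, so $0\neq f^2\in e_E\mathfrak be_E$. Since $e_EBe_E$ is a local domain of dimension $r(u)$, finite over $\wh Z$, the assertion follows.
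\end{proof}

\section{Symbols}

\begin{Emp}\label{E:symb}
{\bf Notation.}
(a) For a bipartition $\ba=(\alpha,\beta)$ of $n$, let $E_{\ba}$ be the corresponding representation of the group of signed permutations, with $E_{(n),\emptyset}$ trivial. In type $D$, the representations $E_{\alpha,\beta}$ and $E_{\beta,\alpha}$ have the same restriction, which is irreducible unless $\alpha=\beta$. We say that $\ba$ {\em labels} the constituents of this restriction.

(b) For integers $r\geq\sigma\geq0$, the {\em $(r,\sigma)$-symbol} of $\ba$ has top and bottom rows
\[
(\alpha_i-r(i-1))_{i\geq1}\qquad\text{and}\qquad(\beta_i-\sigma-r(i-1))_{i\geq1}.
\]
A {\em shuffle} $\omega$ is a way of interleaving two rows into one sequence $z^\omega$, keeping the order in each row, so that for large $i$ their $i$-th entries take places $2i-1$ and $2i$. It {\em sorts} the symbol if $z^\omega$ is non-increasing, and then we write $z(\ba):=z^\omega$. Let $z^0$ be the sorted sequence of the empty bipartition. Set
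\[
d^\omega_{r,\sigma}(\ba):=\sum_j(j-1)(z_j^\omega-z_j^0),\qquad d_{r,\sigma}(\ba):=\min_\omega d^\omega_{r,\sigma}(\ba).
\]
The minimum is attained exactly at the sorting shuffles.
\end{Emp}

\begin{Emp}\label{E:spr}
{\bf The Springer correspondence.}
We restate the results of~\cite[\S\S11--13]{Lu1} and~\cite{LS} in this notation; see also~\cite[\S2]{GM}. The parameters $(r,\sigma)$ are as follows.
\[
\begin{array}{c|ccc}
&\Sp_{2n}&\SO_{2n+1}&\SO_{2n}\\ \hline
\text{characteristic }0&(2,1)&(2,2)&(2,0)\\
\text{characteristic }2&(4,2)&&(4,0)
\end{array}
\]

(a) The Springer fiber attached to a representation labeled by $\ba$ has dimension $d_{r,\sigma}(\ba)$. The sequence $z(\ba)$ depends only on the unipotent class. It determines this class, unless $\alpha=\beta$ in type $D$.

(b) In characteristic zero, consider a Jordan type $\la_1\geq\dots\geq\la_l>0$ whose parts are all even (for $\Sp$) or all odd (for $\SO$). Its sequence is
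\[
z_j=\tfrac12(\la_j+1-\sigma)-(j-1)\quad(j\leq l),\qquad z_j=z^0_j\quad(j>l).
\]
For a shuffle, put $\ep_j=1$ if place $j$ is filled from the top row and $j$ is odd, or from the bottom row and $j$ is even. Put $\ep_j=-1$ otherwise.

Assume that $\ep_j=1$ for $j>l$, and that $\ep_j=\ep_{j+1}$ whenever $\la_j=\la_{j+1}$. Then distributing $z$ into two rows according to the shuffle gives a symbol. The corresponding character of the component group sends the element acting by signs $\eta_j$ on the Jordan blocks to $\prod_{\eta_j=-1}\ep_j$.

(c) In characteristic two, the sequence of the element $u_w$ of~\ref{E:uw}(b) is
\[
z_j=\mu_j+1-\tfrac\sigma2-2(j-1)\quad(j\leq k),\qquad z_j=z_j^0\quad(j>k).
\]
\end{Emp}

\begin{Emp}\label{E:lattice}
{\bf Parahoric subgroups.}
Let $V$ be the standard symplectic or orthogonal space over the field of Laurent series. A lattice $\sL\subset V$ with $t\sL^\vee\subset\sL\subset\sL^\vee$ defines a parahoric subgroup, and every maximal one arises in this way. Its reductive quotient is isogenous to the product of the classical groups of $V'=\sL/t\sL^\vee$ and $V''=\sL^\vee/\sL$. The dimension of $V''$ is even, and all pairs of ranks with sum $n$ occur.

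The map $W_K\to W_\fin$ is the standard embedding of the product of the two Weyl groups. If $(2,\sigma')$ and $(2,\sigma'')$ are the parameters of the two factors, then those of $G^\flat$ are
\[
(4,\sigma)=(2,\sigma')+(2,\sigma'').
\]
\end{Emp}

\begin{Lem}\label{L:halves}
Let $E\in\Irr W_\fin$ be labeled by $\ba$.

(a) If $K$ is as in~\ref{E:lattice} and $E_K\in\Irr W_K$ occurs in $E$, then $d_K(E_K)\leq d(E)$. In case of equality, $E_K$ has a label $(\ba',\ba'')$ such that $\ba=\ba'+\ba''$ and one shuffle sorts all three symbols. In particular, $z(\ba)=z(\ba')+z(\ba'')$.

(b) Equality holds for some $K$ and $E_K$.
\end{Lem}

\begin{proof}
(a) For some label $(\ba',\ba'')$ of $E_K$, the Littlewood--Richardson coefficients $c^\alpha_{\alpha'\alpha''}$ and $c^\beta_{\beta'\beta''}$ are non-zero. So $\alpha\leq\alpha'+\alpha''$ and $\beta\leq\beta'+\beta''$ in the dominance order. For a fixed $\omega$, the number $d^\omega_{r,\sigma}(\ba)$ is additive in $(r,\sigma,\ba)$, and strictly decreasing for the dominance order. Taking an $\omega$ which sorts $\ba$, we get
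\[
d(E)=d^\omega_{4,\sigma}(\ba)\geq d^\omega_{4,\sigma}(\ba'+\ba'')=d^\omega_{2,\sigma'}(\ba')+d^\omega_{2,\sigma''}(\ba'')\geq d_K(E_K).
\]
The conditions for equality follow.

(b) Choose $f\colon\mathbb Z\to\mathbb Z$ such that $f$ and $\mathrm{id}-f$ are non-decreasing, and
\[
f(z+4)=f(z)+2,\qquad f(0)=0,\qquad f(-\sigma)=-\sigma'.
\]
In types $C$ and $D$, take $f(z)=\lceil z/2\rceil$. In type $B$, take $f(-3)=f(-2)=-2$ and $f(-1)=-1$.

Applying $f$ and $\mathrm{id}-f$ to the entries of the symbol of $\ba$, we get the $(2,\sigma')$-symbol of some $\ba'$ and the $(2,\sigma'')$-symbol of some $\ba''$. We have $\ba=\ba'+\ba''$, and a shuffle which sorts $\ba$ sorts both. So $E_{\ba'}\boxtimes E_{\ba''}$ occurs in $E_{\ba}$, and each of its $W_K$-constituents gives equality. If $E_{\ba}$ splits in type $D$, each half contains such a constituent, because a sign change normalizing $W_K$ interchanges the halves.
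\end{proof}

\begin{Cor}\label{C:dw}
The number $d(w)$ is the maximum of $d(E)$ over the $E\in\Irr W_\fin$ occurring in $M_w^\st$. Moreover, $J'_d\subset\wh J_d$ for every $d$.
\end{Cor}

\begin{proof}
The first assertion follows from Lemmas~\ref{L:red}(a),(b) and~\ref{L:halves}, using~\ref{E:center}(c). Now let $d(E)\geq d>d(w)$. Then $e_EM_w^\st=0$, so $e_E\wh M_w=0$ by~\ref{E:center}(d). Thus the idempotent $e_E$ kills all layers of $\wh A/\wh J_d$, and so it lies in $\wh J_d$.
\end{proof}

\begin{Lem}\label{L:ell}
Let $w$ be elliptic, and $u=u_w$. Then $\dim\Spr_u=\dt_w$. Moreover, there exist $K$ and a point $y\in\Fl^K_\gm$, with reduction in an orbit $\bO$, with the following property. For each $E$ with $u_E=u$, there is an $E_K\in\Irr W_K$ such that:

(i) $E_K$ corresponds to $\bO$ and to a one-dimensional character $\rho$, which is trivial on the stabilizer of $y$ in $T$. If $\rho_E=1$, then $\rho=1$.

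(ii) $d_K(E_K)=\dt_w$, and $E_K$ occurs once in $E$. It occurs in no other $E^*\in\Irr W_\fin$ with $d(E^*)\leq\dt_w$.

Consequently, $d(w)=\dt_w$ and $e_EM_w^\st\simeq\Hom_{W_K}(E_K,M_w^\st)\neq0$, as representations of $\Pi$.
\end{Lem}

\begin{proof}
By~\ref{E:spr}(a),(c), we have $\dim\Spr_u=\sum_j(j-1)\mu_j$ in types $B$ and $C$. In type $D$ one subtracts $k/2$. The roots within the $j$-th cycle contribute $\mu_j$ to the valuation $v$ of the discriminant of $\gm$, or $\mu_j-1$ in type $D$. The roots joining cycles $j<j'$ contribute $2\mu_{j'}$. So the formula $\dt_w=(v-n)/2$ of~\cite{Be} gives the same number.

The space $V$ is an orthogonal sum of totally ramified field extensions $F_j$ of degrees $2\mu_j$, together with a line in type $B$. On $F_j$, the element $\gm$ is multiplication by a uniformizer $\gm_j$ with $\ov\gm_j=-\gm_j$. The form is $\operatorname{Tr}(c_ja\ov b)$, where the valuation of $c_j$ is odd in the symplectic case and even in the orthogonal case.

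For the fractional ideal $\sL_j=(\gm_j^m)$, the relative dimension of $\sL_j^\vee$ and $\sL_j$ is $2m+\operatorname{val}(c_j)+2\mu_j-1$. Hence we can arrange that $F_j$ contributes Jordan blocks of any sizes $\la_j'$ and $\la_j''$ to $V'$ and $V''$, provided that $\la'_j+\la''_j=2\mu_j$ and the sizes have the parity of~\ref{E:spr}(b).

In type $C$, we choose $\la_j'=2\lceil\mu_j/2\rceil$ and $\la_j''=2\lfloor\mu_j/2\rfloor$. In types $B$ and $D$, we choose the two sequences to be
\[
(2\lfloor\mu_j/2\rfloor+1)_{j\leq k}\qquad\text{and}\qquad(2\lceil\mu_j/2\rceil-1)_{j\leq k}.
\]
The first is placed on $V'$ if $k$ is even, and on $V''$ if $k$ is odd. Since $\dim V''$ is even, the extra line in type $B$ then appends a part $1$ to the first sequence. This defines a lattice, and so $K$, $y$ and $\bO$. By~\ref{E:spr}(b),(c), the sequences of $\la'$, $\la''$ and $u$ satisfy $z'+z''=z$.

Let $\ba$ label $E$, where $u_E=u$. Entries in one row of its symbol differ by at least $4$. So it has a sorting shuffle with $\ep_j=1$ for $j>k$, and with $\ep_j=\ep_{j+1}$ whenever $j<k$ and $\mu_j-\mu_{j+1}\leq1$. In types $B$ and $C$, the last condition also holds for $j=k$, with $\mu_{k+1}=0$. By our choice of $\la'$ and $\la''$, this shuffle satisfies the assumptions of~\ref{E:spr}(b) for both of them. Distributing $z'$ and $z''$ accordingly, we get $\ba'$ and $\ba''$ with sum $\ba$. Set $E_K:=E_{\ba'}\boxtimes E_{\ba''}$. It is irreducible, because $z_1'>z_2'$ and $z_1''>z_2''$.

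An element of $T$ acts on $F_j$ by a unit $c$ with $c\ov c=1$, whose residue is a sign $\eta_j$. It acts trivially on the extra line. Up to a unipotent factor, it acts by $\eta_j$ on the $j$-th blocks of both $V'$ and $V''$. So $\rho$ takes the value $\prod_{\eta_j=-1}\ep_j^2=1$ on it. If $\rho_E=1$, we can choose $\ba$ so that all $\ep_j=1$. This proves (i).

The common sorting shuffle gives $d_K(E_K)=d(E)=\dt_w$. If $E_K$ occurs in $E^*$ and $d(E^*)\leq\dt_w$, we are in the equality case of Lemma~\ref{L:halves}(a). A common sorting shuffle puts $z_1'$ and $z_1''$ in the same row. This determines the label of $E_K$, up to interchanging the rows of both factors in type $D$. So $E^*=E$. The multiplicity is one, because $c^{\alpha'+\alpha''}_{\alpha'\alpha''}=c^{\beta'+\beta''}_{\beta'\beta''}=1$. This proves (ii).

The fiber over $y$ shows that $d(w)=\dt_w$. The last isomorphism follows from (ii), Corollary~\ref{C:dw} and~\ref{E:center}(c). By (i) and~\ref{E:cycles}(c), the $T$-orbit of $y$ contributes a line to $\Hom_{W_K}(E_K,M_w^\st)$.
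\end{proof}

\section{Proof of Theorem~\ref{T:main}}

We argue by induction on $n$.

\begin{Emp}\label{E:nonell}
{\bf The non-elliptic case.}
Assume that $w$ is elliptic in $W_L$ for a proper Levi subgroup $L$. Part (a) of the theorem holds for the derived group of $L$. Indeed, it holds for the symplectic or spin factor by induction, and for the other factors both fibers are points.

By the induction theorem for Springer representations~\cite{Lu4}, valid in every characteristic, $H^*(\Spr_u)$ is induced from the cohomology of the Springer fiber of $u$ in the Levi subgroup of $G^\flat$. (The theorem concerns alternating sums, and odd cohomology vanishes.) So Theorem~\ref{T:main}(a) for $w$ follows from Lemma~\ref{L:Levi}.
\end{Emp}

\begin{Lem}\label{L:visible}
For every $E\in\Irr W_\fin$, there is a class $w$ such that $E$ occurs in $M_w^\st$, $d(w)=d(E)$ and $\dim\ft^w=r(u_E)$.
\end{Lem}

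\begin{proof}
The element $u=u_E$ is distinguished in the centralizer of a maximal torus of $Z_u$. This is a Levi subgroup whose center has dimension $r(u)$. By Hesselink's normal form~\cite{He}, a distinguished unipotent element of a symplectic or orthogonal group is an orthogonal sum of single Jordan blocks of even size. Hence $u=u_w$ for some $w$ which is elliptic in this Levi subgroup, and $\dim\ft^w=r(u)$.

If $w$ is elliptic in $W_\fin$, we conclude by Lemma~\ref{L:ell}. Otherwise $M_w^\st\simeq H^*(\Spr_u)$ by~\ref{E:nonell}. This contains $E$, and all its constituents belong to classes containing $u$ in their closure. So $d(w)=d(E)$ by Corollary~\ref{C:dw}.
\end{proof}

The next statement compares the two chains of ideals. We first use it to finish the proof of the theorem.

\begin{Prop}\label{P:main}
(a) We have $\wh J_d=J'_d$ for every $d$.

(b) If $d(E)<d(w)$, then $E^\sharp\Lo_AM_w=0$.
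\end{Prop}

\begin{Emp}
{\bf The elliptic case.}
Let $w$ be elliptic, $u=u_w$ and $d=\dt_w=d(w)$. The group $\Pi$ is finite, and $M:=M_w^\st=\wh M_w$ is an $\ov A$-module. For $d(E)=d$, set $U_E:=e_EM$.

(a) {\em The non-zero $U_E$ are irreducible, pairwise non-isomorphic representations of $\Pi$, and $\rad B$ kills $eM$.}

Every class $w'$ with $d(w')=d$ has $\dt_{w'}\geq d=\dt_w$. By Proposition~\ref{P:layers}(b), $\C H_w$ is therefore a quotient of $J_d/J_{d+1}$. By Proposition~\ref{P:main}(a), we get a surjection of left $B$-modules
\[
B=e(\wh J_d/\wh J_{d+1})e\to(eM\otimes eM)_\Pi.
\]
It factors through the image of $B$ in $\End_\Pi(eM)$. As $eM$ is self-dual, its target has the same dimension as $\End_\Pi(eM)$. So $B\to\End_\Pi(eM)$ is surjective. Thus the semisimple algebra $\End_\Pi(eM)$ is a quotient of $B/\rad B=\prod\Q e_E$, which is our claim.

(b) {\em We have $M\simeq\bigoplus_{d(E)=d}\Delta(E)\otimes U_E$.}

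By (a), the right-hand side is $M':=\ov Ae\otimes_BeM$. Let $Y$ be the sum of all $E$ with $d(E)<d$. Then $Y^\sharp\Lo M'=0$ by Proposition~\ref{P:green}(a),(b), and $Y^\sharp\Lo M=0$ by Proposition~\ref{P:main}(b). So the cone of $M'\to M$ has zero derived tensor product with $Y^\sharp$.

The homology of this cone is killed by $e$, so all its composition factors occur in $Y$. Its lowest non-zero homology would then have non-zero tensor product with $Y^\sharp$. Hence the cone is zero.

(c) {\em We have $U_E\neq0$ if and only if $u_E=u$.}

Assume that $U_E\neq0$. By Lemma~\ref{L:halves}(b), $E$ contains some $E_K$ with $d_K(E_K)=d$. Let $\bO$ be the orbit of $E_K$, and let $E_K^0$ correspond to $(\bO,1)$. By~\ref{E:cycles}(c), $\Hom_{W_K}(E_K^0,M)$ is a non-zero permutation representation of $\Pi$.

Hence $E_K^0$ occurs in some constituent $E^*$ of $M^\Pi$. By Lemma~\ref{L:halves}(a), we have $d(E^*)=d$, and the sequences $z$ of $E$ and $E^*$ coincide, both being the sum of the two sequences of $\bO$. By (a), $U_{E^*}$ is trivial, and this determines $E^*$ independently of $E$. So all $E$ with $U_E\neq0$ have the same sequence $z$. By Lemma~\ref{L:ell}, they include all $E$ with $u_E=u$. The claim now follows from~\ref{E:spr}(a).

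(d) {\em If $u_E=u$, then $\dim U_E=1$. If in addition $\rho_E=1$, then $U_E$ is trivial.}

Take $K$ and $\bO$ from Lemma~\ref{L:ell}, and let $X\subset\Fl_\gm^K$ be the set of points with reduction in $\bO$. It is finite, because the fibers over it have dimension $\dt_w$. If $\rho_E=1$, then $U_E$ is the permutation representation on $X/T$, by Lemma~\ref{L:ell} and~\ref{E:cycles}(c). It is irreducible by (a), so $X$ is a single $T$-orbit and $U_E$ is trivial. For any other $E$, the same two statements now give $\dim U_E=1$.

(e) Thus $M\simeq\bigoplus_{u_E=u}\Delta(E)$. The group $\Pi$ acts on the summands by distinct characters, and the trivial one corresponds to $\rho_E=1$. By Proposition~\ref{P:green}(b) and~\ref{E:green}(b), these summands are the $\Gamma_u$-isotypic parts of $H^*(\Spr_u)$. Finally, the number of left $S$-cells in $W_w$ is $\dim(M_w)_\Pi=\dim M^\Pi$. This proves Theorem~\ref{T:main}. \qed
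\end{Emp}

\section{Proof of Proposition~\ref{P:main}}

We have $\wh J_0=\wh A=J'_0$. Assume that $\wh J_d=J'_d$. By Corollary~\ref{C:dw}, we can form the two-sided ideal
\[
N:=\wh J_{d+1}/J'_{d+1}\subset\ov A,
\]
which is stable under $\sharp$. We have to show that $N=0$, and that assertion (b) holds when $d(w)=d$.

\begin{Emp}\label{E:step1}
{\bf Step 1: $eNe=0$.}
Let $d(E)=d$, and choose $w$ as in Lemma~\ref{L:visible}. Since $d(w)=d$, the ideal $\wh J_{d+1}$ kills $\wh M_w$. So $e_E\wh M_w$ is a module over $e_E(B/eNe)e_E$. By~\ref{E:center}(d), it is non-zero, of dimension $r(u_E)$ over $\wh Z$. As this holds for every such $E$, Proposition~\ref{P:green}(c) gives $eNe=0$.
\end{Emp}

\begin{Emp}\label{E:step2}
{\bf Step 2: $eN=Ne=0$.}
Put $B_0=B/\rad B$ and $\Delta=\ov Ae\otimes_BB_0$. By Proposition~\ref{P:green}(a),(b), the module $\Delta$ has finite length, and
\[
\Delta^\sharp\Lo\wh J_{d+1}=\Delta^\sharp\Lo N=B_0\Lo_BeN,\qquad
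\langle J_{d+1}\rangle_\Delta=B_0\Lo_BeNe\Lo_BB_0.
\]
The second complex is zero by~\ref{E:step1}. So Lemma~\ref{L:parity} shows that $\Delta^\sharp\Lo M_w=0$ for all $w$ with $d(w)>d$.

Since $M_w$ is projective over $\Q[\Pi]$, we get $\Delta^\sharp\Lo\C H_w=0$ for these $w$. Hence the first complex is zero as well. By Nakayama's lemma, $eN=0$. Applying $\sharp$, we get $Ne=0$.
\end{Emp}

\begin{Emp}
{\bf Step 3: $N=0$.}
Let $Y$ be the sum of all $E$ with $d(E)<d$. Consider the exact sequence
\[
0\to N\to J'_d/J'_{d+1}\to\wh J_d/\wh J_{d+1}\to0.
\]
By Proposition~\ref{P:green}(a), we have $\langle J'_d/J'_{d+1}\rangle_Y=0$. Therefore
\[
\langle J_d/J_{d+1}\rangle_Y\simeq\langle N\rangle_Y[1].
\]
By~\ref{E:step2}, $N$ is a bimodule over $\wh A/J'_d$, and the simple modules of this algebra are the summands of $Y$. If $N$ were non-zero, Nakayama's lemma would give $Y^\sharp\otimes N\otimes Y\neq0$. Then the lowest homology of $\langle J_d/J_{d+1}\rangle_Y$ would lie in degree one, contradicting Lemma~\ref{L:parity}. Hence $N=0$, that is, $\wh J_{d+1}=J'_{d+1}$.

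It follows that $\langle J_d/J_{d+1}\rangle_Y=0$. Using Lemma~\ref{L:parity} once more, we get $Y^\sharp\Lo M_w=0$ whenever $d(w)=d$. This is assertion (b). \qed
\end{Emp}

\begin{thebibliography}{BKV}

\bibitem[B]{Be} R.~Bezrukavnikov, {\em The dimension of the fixed point set on affine flag manifolds}, Math.\ Res.\ Lett.\ {\bf 3} (1996), 185--189.

\bibitem[BH]{BH} P.~Boixeda Alvarez, D.~K.~Hoang, {\em Affine Springer fibers and Slodowy varieties}, arXiv:2611.15962.

\bibitem[BKV]{BKV} A.~Bouthier, D.~Kazhdan, Y.~Varshavsky, {\em Perverse sheaves on infinite-dimensional stacks, and affine Springer theory}, arXiv:2003.01428 (numbering as quoted in~\cite{FKV}).

\bibitem[C1]{Ch1} A.~Chua, {\em Kazhdan--Lusztig map and Langlands duality}, arXiv:2403.07080.

\bibitem[C2]{Ch2} A.~Chua, {\em Minimal reduction type and affine Springer fibers}, arXiv:2504.05113.

\bibitem[FKV]{FKV} M.~Finkelberg, D.~Kazhdan, Y.~Varshavsky, {\em Lusztig conjectures on $S$-cells in affine Weyl groups}, arXiv:2006.00451.

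\bibitem[GM]{GM} M.~Geck, G.~Malle, {\em On the existence of a unipotent support for the irreducible characters of a finite group of Lie type}, Trans.\ Amer.\ Math.\ Soc.\ {\bf 352} (2000), 429--456.

\bibitem[He]{He} W.~H.~Hesselink, {\em Nilpotency in classical groups over a field of characteristic $2$}, Math.\ Z.\ {\bf 166} (1979), 165--181.

\bibitem[Ho]{Ho} R.~Hotta, {\em A local formula for Springer's representation}, Adv.\ Stud.\ Pure Math.\ {\bf 6} (1985), 127--138.

\bibitem[K]{Ka} S.~Kato, {\em A homological study of Green polynomials}, Ann.\ Sci.\ \'Ec.\ Norm.\ Sup\'er.\ {\bf 48} (2015), 1035--1074.

\bibitem[KL1]{KL1} D.~Kazhdan, G.~Lusztig, {\em A topological approach to Springer's representations}, Adv.\ Math.\ {\bf 38} (1980), 222--228.

\bibitem[KL2]{KL2} D.~Kazhdan, G.~Lusztig, {\em Fixed point varieties on affine flag manifolds}, Israel J.\ Math.\ {\bf 62} (1988), 129--168.

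\bibitem[KT]{KT} O.~Kivinen, C.-C.~Tsai, {\em Shalika germs for tamely ramified elements in $GL_n$}, arXiv:2209.02509.

\bibitem[Lu1]{Lu1} G.~Lusztig, {\em Intersection cohomology complexes on a reductive group}, Invent.\ Math.\ {\bf 75} (1984), 205--272.

\bibitem[Lu2]{Lu2} G.~Lusztig, {\em Character sheaves V}, Adv.\ Math.\ {\bf 61} (1986), 103--155.

\bibitem[Lu3]{Lu3} G.~Lusztig, {\em Affine Weyl groups and conjugacy classes in Weyl groups}, Transform.\ Groups {\bf 1} (1996), 83--97.

\bibitem[Lu4]{Lu4} G.~Lusztig, {\em An induction theorem for Springer's representations}, Adv.\ Stud.\ Pure Math.\ {\bf 40} (2004), 253--259.

\bibitem[Lu5]{Lu5} G.~Lusztig, {\em From conjugacy classes in the Weyl group to unipotent classes}, Represent.\ Theory {\bf 15} (2011), 494--530.

\bibitem[Lu6]{Lu6} G.~Lusztig, {\em On conjugacy classes in a reductive group}, Progr.\ Math.\ {\bf 312} (2015), 333--363.

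\bibitem[Lu7]{Lu7} G.~Lusztig, {\em On two-dimensional affine Springer fibres}, arXiv:2611.18938.

\bibitem[LS]{LS} G.~Lusztig, N.~Spaltenstein, {\em On the generalized Springer correspondence for classical groups}, Adv.\ Stud.\ Pure Math.\ {\bf 6} (1985), 289--316.

\bibitem[OY]{OY} A.~Oblomkov, Z.~Yun, {\em Geometric representations of graded and rational Cherednik algebras}, Adv.\ Math.\ {\bf 292} (2016), 601--706.

\bibitem[T]{Ts} C.-C.~Tsai, {\em Components of affine Springer fibers}, arXiv:1609.05176.

\bibitem[Y1]{Y1} Z.~Yun, {\em The spherical part of the local and global Springer actions}, Math.\ Ann.\ {\bf 359} (2014), 557--594 (numbering of arXiv:1106.2259).

\bibitem[Y2]{Y2} Z.~Yun, {\em Minimal reduction type and the Kazhdan--Lusztig map}, arXiv:2010.13642.

\bibitem[Y3]{Y3} Z.~Yun, {\em Perverse filtration on the cohomology of affine Springer fibers}, arXiv:2606.01507.

\end{thebibliography}
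\end{document}
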